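\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\rc}{rc}
\DeclareMathOperator{\tsr}{tsr}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Comparison without Rokhlin towers]{Comparison without Rokhlin towers for aperiodic homeomorphisms of finite dynamical dimension}
\author{Claude}
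\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider crossed products by aperiodic homeomorphisms of compact metrizable spaces. Assuming neither minimality nor the existence of Rokhlin towers, we prove that the radius of comparison is at most half of Meyerovitch's dynamical dimension, and that the stable rank exceeds this bound by at most two. The constant one half is optimal already among systems of mean dimension zero. In particular, mean dimension does not control comparison for free actions.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Connes \cite{Co} and Kishimoto \cite{Ki}, the standard way to understand a free automorphism of an operator algebra has been to construct Rokhlin towers for it. For the regularity of crossed products the appropriate towers are those of Hirshberg, Winter and Zacharias \cite{HWZ}. They exist for minimal homeomorphisms of infinite, finite dimensional compact metrizable spaces \cite{HWZ}. Liao \cite{Li}, building on work of Matui and Sato, obtained them for strongly outer automorphisms of simple $C^*$-algebras of finite nuclear dimension, under conditions on the traces. Both results follow one pattern: freeness and a finite dimension give towers, and towers give a regular crossed product.

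For a homeomorphism $T$ of an infinite dimensional space $X$, regularity becomes a matter of degree. It is measured by Toms' radius of comparison \cite{To}. Following the examples of Giol and Kerr \cite{GK}, Phillips and Toms conjectured that
\[
\rc(C(X)\rtimes_T\Z)=\tfrac12\mdim(X,T)
\]
when $T$ is minimal and $X$ is infinite. The case of mean dimension zero is due to Elliott and Niu \cite{EN1}, and the upper bound to Niu \cite{Ni}. The equality was recently proved by OpenAI \cite{OA}. Elliott and Niu \cite{EN2} extended it to free minimal actions of amenable groups with the uniform Rokhlin property and comparison of open sets.

These upper bounds all come from towers. For a free $\Z$-action, the uniform Rokhlin property is equivalent to the marker property (see \cite{Na}), and this can fail \cite{TTY,Sh1,DL}. In that case the orbits cannot be cut continuously into long segments, and the subhomogeneous approximations used in the papers above are unavailable. We show that freeness and a finite dimension still control the crossed product. The relevant invariant is the dynamical dimension $\dim(X,T)$ of Meyerovitch \cite{Me}, recalled in Section 2.

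\begin{thm}\label{thm:main}
Let $T$ be a homeomorphism without periodic points of a compact metrizable space $X$, and suppose that $\dim(X,T)<\infty$. Then
\[
\rc(C(X)\rtimes_T\Z)\le \tfrac12\dim(X,T),\qquad
\tsr(C(X)\rtimes_T\Z)\le \big\lfloor\tfrac12\dim(X,T)\big\rfloor+2 .
\]
\end{thm}

Under the marker property $\dim(X,T)=\mdim(X,T)$ \cite{Me}. So Theorem \ref{thm:main} contains the upper bound in the Phillips--Toms formula for $\Z$, and gives it a proof of a different kind. It also applies to every aperiodic subshift of a cubical shift.

\begin{cor}\label{cor:main}
If $X\subseteq([0,1]^d)^\Z$ is a nonempty closed shift-invariant set without periodic points, then $C(X)\rtimes\Z$ has radius of comparison at most $d/2$ and stable rank at most $\lfloor d/2\rfloor+2$.
\end{cor}

The next result shows that the constant $\frac12$ cannot be improved, and that no function of the mean dimension can take the place of $\dim(X,T)$ in the bound for the radius of comparison.

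\begin{thm}\label{thm:sharp}
For every $d\in\N$ and $\delta>0$ there is an aperiodic closed subshift $X\subseteq([0,1]^{2d})^\Z$ such that
\[
\mdim(X,T)=0\qquad\text{and}\qquad d-\delta\le\rc(C(X)\rtimes_T\Z)\le d .
\]
\end{thm}

These systems have dynamical dimension between $2d-2\delta$ and $2d$. Their radius of comparison is therefore within $\delta$ of $\frac12\dim(X,T)$, and for $\delta<d$ they lack the marker property. It is natural to ask whether $\rc=\frac12\dim(X,T)$ for all aperiodic homeomorphisms. We do not prove the lower bound in this generality. Our method also uses the order on $\Z$, and it does not address the Phillips--Toms conjecture for other amenable groups.

The use of the Borsuk--Ulam theorem on periodic points in Theorem \ref{thm:sharp} follows Tsukamoto, Tsutaya and Yoshinaga \cite{TTY}. Dynamical dimension in the absence of markers is studied by Shi \cite{Sh2}. It is shown in \cite{OT} that a failure of the marker property is always witnessed by a subsystem of mean dimension zero, which suggested looking for examples of this kind.

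\section{Preliminaries and Overview}

We first fix definitions and notation, and then outline the proof of Theorem \ref{thm:main}. Throughout, $A=C(X)\rtimes_T\Z$, and $u\in A$ is the canonical unitary. The letter $\mu$ ranges over the $T$-invariant Borel probability measures on $X$. Intervals of times, such as $[0,n)$, are intervals in $\Z$.

\begin{defn} (\cite{Me})
For a finite open cover $\mathcal V$ of $X$ put $\ord(\mathcal V,x)=|\{V\in\mathcal V:x\in V\}|-1$. The \emph{dynamical dimension} of $(X,T)$ is
\[
\dim(X,T)=\sup_{\mathcal U}\ \inf_{\mathcal V}\ \sup_\mu\int_X\ord(\mathcal V,x)\,d\mu(x),
\]
where $\mathcal U$ runs over finite open covers and $\mathcal V$ over finite open refinements of $\mathcal U$.
\end{defn}

By \cite{Me}, this invariant does not increase on passing to a subsystem, and it equals $d$ for the shift on $([0,1]^d)^\Z$.

We will use a standard consequence of the compactness of the set of invariant measures. If $g\in C(X,\R)$ and $\int g\,d\mu<0$ for all $\mu$, then there are $C,\kappa>0$ such that
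\begin{equation}\label{eq:ergodic}
\sum_{t\in J}g(T^tx)\le C-\kappa|J|\qquad(x\in X,\ J\text{ a finite interval}).
\end{equation}

\begin{defn} (\cite{To,Ri})
For positive $a,b\in M_k(A)$ write $a\precsim b$ if $v_n^*bv_n\to a$ for some sequence $(v_n)$. For a tracial state $\tau$ put $d_\tau(a)=\lim_n(\Tr\otimes\tau)(a^{1/n})$. The \emph{radius of comparison} $\rc(A)$ is the infimum of the numbers $r>0$ such that, for all $k$, $a$ and $b$, we have $a\precsim b$ whenever $d_\tau(a)+r<d_\tau(b)$ for every $\tau$. The \emph{stable rank} $\tsr(A)$ is the least $k$ such that the tuples $(v_1,\dots,v_k)$ with $\sum v_i^*v_i$ invertible are dense in $A^k$.
\end{defn}

Quasitraces need not be considered, since $A$ is nuclear. If $y$ is self-adjoint, $z$ is positive and $y\le z$, then $y_+^3\le y_+zy_+$, so $y_+\precsim z$. Also, $a\precsim b$ as soon as $(a-\delta)_+\precsim b$ for all $\delta>0$.

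For $x\in X$ let $\pi_x$ be the representation of $A$ on $\ell^2(\Z)$ given by $\pi_x(f)\delta_t=f(T^tx)\delta_t$ and $\pi_x(u)\delta_t=\delta_{t+1}$. The family $(\pi_x)_x$ is faithful. For $a\in M_k(A)$ we view $\pi_x(a)$ as a $\Z\times\Z$ matrix with entries in $M_k$. It satisfies
\[
\pi_x(a)_{t,t+j}=\pi_{T^tx}(a)_{0,j}.
\]
We say that $a$ has \emph{propagation} at most $R$ if these entries vanish for $|j|>R$. Such an element is specified by arbitrary continuous \emph{coefficients} $x\mapsto\pi_x(a)_{0,j}$, $|j|\le R$, and its norm is at most the sum of their norms. Elements of finite propagation are dense.

We abbreviate $\ell^2(J,\C^k)$ to $\ell^2(J)$, write $1_J$ for the projection onto it, and put $\|\xi\|_J=\|1_J\xi\|$. The compression of $\pi_x(a)$ to $\ell^2(J)$ is denoted by $a_x^J$.

Each $\mu$ gives a trace $\tau_\mu(a)=\int\Tr\pi_x(a)_{0,0}\,d\mu(x)$. If $T$ is aperiodic, then every tracial state $\tau$ of $A$ has this form. Indeed, if $f\ge0$ is supported in a set $U$ with $U\cap T^nU=\emptyset$, then $\tau(fu^n)=\tau(f^{1/2}u^nf^{1/2})=0$, and for $n\neq0$ such functions span $C(X)$.

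Here is the plan. To prove $a\precsim b$ we look for $v\in M_k(A)$ such that, in every $\pi_x$, the operator $bv$ is bounded below on a spectral subspace of $a$. We take for $v$ a random band operator. Its coefficients are obtained from a partition of unity by attaching independent Gaussian matrices to each member, or \emph{colour}. On an orbit segment of length $n$, a vector in the kernel must satisfy about $2rn$ more real equations than it has degrees of freedom, where $r$ is the gap between the ranks. The partition of unity contributes about $n\dim(X,T)$ real parameters. So no such vector should exist if $2r>\dim(X,T)$.

There are two obstacles. First, spectral subspaces are only approximately local. The parameter count must therefore be quantitative, and the number of colours must be polynomial in the length of the segment. Second, $\dim(X,T)$ bounds the number of parameters only on average, over lengths that can be far greater than the length on which the colours are distinct.

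Section 4 deals with both. A stretch of an orbit that carries too many parameters has bounded length, so there we can replace the colours by a clock. The price is that the new colours are distinct only over short distances. Section 5 shows that this suffices for a unique continuation property, provided that the random band lies on one side of the diagonal. A vector in the kernel must then persist until it reaches a long segment on which the parameter count is valid. The main theorem is deduced in Section 6. We begin with the examples.

\section{Aperiodic subshifts of mean dimension zero}

Fix $d\in\N$ and $0<\e<1/5$, and put $\e_j=2^{-j}\e$ for $j\ge1$. Let $Y$ be the space of sequences $x=(x_t)_{t\in\Z}$ in $\C^d$ whose real coordinates $x_t^1,\dots,x_t^{2d}$ lie in $[-1,1]$. With $(Tx)_t=x_{t+1}$, this is the shift on $([0,1]^{2d})^\Z$. For $\Psi\in\ell^1(\Z)$ write $\hat\Psi(\vartheta)=\sum_t\Psi(t)\exp(2\pi it\vartheta)$, where $\vartheta\in\R/\Z$. We make three choices.
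\begin{itemize}
\item Let $\Psi_0\in\ell^1(\Z)$ be nonnegative, with $\Psi_0(0)>0$ and with $\hat\Psi_0$ supported in $[-\e,\e]$. One can take $\hat\Psi_0$ to be a tent function.
\item Enumerate $\mathbb Q/\Z$ as $\vartheta_1,\vartheta_2,\dots$. Choose $\Psi_j\in\ell^1(\Z)$ so that $\hat\Psi_j(\vartheta_j)\ne0$ and $\hat\Psi_j$ is supported in an arc of length $\e_j$.
\item Choose integers $n_j\ge 2dj/\e_j$. For $0\le i<n_j$ let $O_{j,i}\subseteq[-1,1]$ be a finite union of open intervals whose complementary components have length less than $1/j$. For fixed $j$ we take these sets to have disjoint closures. Choose continuous functions $\chi_{j,i}\ge0$ with $\chi_{j,i}=1$ on $O_{j,i}$ and $\sum_i\chi_{j,i}\le1$.
\end{itemize}
Staggered grids like the $O_{j,i}$ are a classical device of dimension theory; compare the brickwall covers of \cite{Me}. Put
\[
\sigma_j(x)=\Big(\sum_{i=0}^{n_j-1}\sum_{\nu=1}^{2d}\chi_{j,i}(x_i^\nu)-\frac{2d}{\e_j}\Big)_+ .
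\]
Let $X_M$ be the set of $x\in Y$ such that, for all $t\in\Z$ and $1\le j\le M$,
\begin{enumerate}
\item[(a)] $\sum_{l}\Psi_0(l)\,|x_{t+l}|^2\ge\Psi_0(0)$;
\item[(b)] $\sum_l\Psi_j(l)\,x_{t+l}=0$;
\item[(c)] $\sigma_j(T^tx)=0$.
\end{enumerate}
These sets are closed and invariant. In this section $X=\bigcap_MX_M$.

\begin{lem}\label{lem:example}
The system $(X,T)$ has no periodic points and has mean dimension zero.
\end{lem}
\begin{proof}
A periodic sequence is a finite sum of exponentials with rational frequencies. By (b) each of them has coefficient zero, and this contradicts (a).

Let $W_\delta(n)$ be the least dimension of a polyhedron that receives a continuous map from $X|_{[0,n)}$ with fibres of diameter less than $\delta$ in the supremum norm. This quantity is subadditive in $n$, and $\mdim(X,T)\le\sup_{\delta>0}\inf_nW_\delta(n)/n$ (cf. \cite{LW}). Apply to the coordinate $x_i^\nu$ the function $y\mapsto\mathrm{length}(O_{j,i}\cap[-1,y])$. This function has fibres of diameter less than $1/j$, and takes finitely many values off $O_{j,i}$. By (c), at most $2d/\e_j$ of the coordinates $x_i^\nu$ lie in their sets $O_{j,i}$. So the image of $X|_{[0,n_j)}$ lies in a finite union of affine subspaces of dimension at most $2d/\e_j$. Hence $W_\delta(n_j)/n_j\le1/j$ whenever $1/j\le\delta$.
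\end{proof}

For a prime $q$ let $Y_q$ be the set of $q$-periodic points of $Y$. The group $\Z/q$ acts on it through $T$.

\begin{lem}\label{lem:BU}
Let $W$ be a complex representation of $\Z/q$ without nonzero invariant vectors, such that
\[
\dim W<(d-(d+2)\e)q-d(M+1).
\]
Then every continuous equivariant map $F:Y_q\to W$ vanishes at some point of $X_M\cap Y_q$.
\end{lem}
\begin{proof}
For a $q$-periodic sequence $y$ put $\hat y(l)=\sum_{t=0}^{q-1}y_t\exp(-2\pi ilt/q)$. Let $S$ be the set of $x\in Y_q$ such that $\hat x(0)=0$ and $\max_{t,\nu}|x_t^\nu|=1$. It is the unit sphere of a norm on a complex representation of dimension $d(q-1)$ without nonzero invariant vectors. On $S$ consider the equations
\begin{itemize}
\item $\hat y(l)=0$ for $1\le l\le\e q$, where $y_t=|x_t|^2$;
\item $\hat x(l)=0$ for all $1\le l<q$ such that $\hat\Psi_j(l/q)\ne0$ for some $1\le j\le M$;
\item $\hat z_j(l)=0$ for $1\le l\le\e_jq$ and $1\le j\le M$, where $z_{j,t}=\sigma_j(T^tx)$;
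\item $F(x)=0$.
\end{itemize}
Their left sides form an equivariant map into a representation without nonzero invariant vectors. Its dimension is at most
\[
\e q+d(\e q+M)+\e q+\dim W<d(q-1).
\]
By the Borsuk--Ulam theorem for $\Z/q$ \cite{Do}, there is no equivariant map from a free $\Z/q$-sphere to one of smaller dimension. So the equations have a common solution $x\in S$.

The first equations make the left side of (a) independent of $t$. Since some $|x_t|\ge1$, condition (a) holds. The second equations give (b). Finally,
\[
\sum_{t=0}^{q-1}\sum_{i,\nu}\chi_{j,i}(x_{t+i}^\nu)=\sum_{t=0}^{q-1}\sum_{\nu}\sum_i\chi_{j,i}(x_t^\nu)\le2dq,
\]
so $z_j$ has at most $\lfloor\e_jq\rfloor$ nonzero terms in a period. The third equations form a Vandermonde system in these terms. Hence $z_j=0$, which is (c).
\end{proof}

\begin{prop}\label{prop:lower}
The set $X$ is nonempty, and $\rc(C(X)\rtimes\Z)\ge d-(d+4)\e$.
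\end{prop}
\begin{proof}
Lemma \ref{lem:BU} with $W=0$ and $q$ large shows that every $X_M$ is nonempty. Hence so is $X$.

Suppose that $\rc(A)<r<d-(d+4)\e$. Take nonnegative continuous functions $g,h$ on the unit circle as follows, with arc length normalized to have total mass one. The set $\{g>0\}$ is an arc of length $\e$, and $g(1)=1$. The set $\{h>0\}$ is an arc of length $(r+2\e)/d$, and $h(1)=0$. Under every tracial state of $A$ the unitary $u$ has Haar distribution. Therefore $g(u)\oplus0\precsim h(u)\otimes1_d$, and there are $v_1,\dots,v_d\in A$ with
\[
\Big\|\sum_iv_i^*h(u)v_i-g(u)\Big\|<1 .
\]
Lift the $v_i$ to $C(Y)\rtimes\Z$. Since $A$ is the inductive limit of the quotients $C(X_M)\rtimes\Z$, the inequality holds in $C(X_M)\rtimes\Z$ for some $M$.

For $x\in Y_q$ let $\bar\pi_x$ be the representation of $C(Y)\rtimes\Z$ on $\ell^2(\Z/q)$ given by the same formulas as $\pi_x$. Let $\xi_0$ be the constant unit vector, and put
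\[
F(x)=\big(\bar\pi_x(h(u)v_i)\xi_0\big)_{i=1}^d .
\]
The cyclic shift $U=\bar\pi_x(u)$ does not depend on $x$, and $F(Tx)=U^*F(x)$. The values of $F$ lie in $W=(\operatorname{ran}h(U))^d$. This space has no nonzero invariant vectors, and $\dim W\le(r+2\e)q+d$. For large $q$, Lemma \ref{lem:BU} gives $x\in X_M\cap Y_q$ with $F(x)=0$. But $\ip{g(U)\xi_0,\xi_0}=1$, which contradicts the norm inequality.
\end{proof}

\section{Colourings with few parameters}

From now on $T$ is an arbitrary aperiodic homeomorphism, and $D$ is a real number with $D>\dim(X,T)$.

A \emph{colouring} with $N$ colours is a continuous map $\varphi$ from $X$ to the simplex of probability vectors in $\R^N$. It is \emph{$n$-free} if $\varphi(x)$ and $\varphi(T^tx)$ have disjoint supports for all $x$ and $1\le t\le n$. In this section Euclidean spaces carry the $\ell^1$-norm.

Let $\Phi$ map $X$ into a Euclidean space, and let $X'\subseteq X$. We write $\cov_\eta(X',\Phi,n)$ for the least size of a partition of $X'$ such that $\|\Phi(T^tx)-\Phi(T^tx')\|\le\eta$ whenever $x,x'$ lie in the same piece and $t\in[0,n)$. The aim of this section is the following statement.

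\begin{prop}\label{prop:colour}
Let $K\ge3$ be an integer, let $f:X\to\R^m$ be continuous, and let $\e>0$. There is a constant $C$ with the following property. For every large $s\in\N$, with $L=K^2s$, there are
\begin{itemize}
\item a continuous map $f_s$ from $X$ to the convex hull of $f(X)$ with $\|f_s-f\|<\e$,
\item colourings $\varphi$ and $c$, each with at most $s^5$ colours, and
\item a set $H\subseteq X$,
\end{itemize}
such that the following hold.
\begin{enumerate}
\item[(i)] The colouring $\varphi$ is $L$-free and $c$ is $s$-free.
\item[(ii)] If $T^tx\in H$ for all $t\in[0,L)$, then the vectors $c(T^tx)$, $t\in[0,L)$, have pairwise disjoint supports.
\item[(iii)] Fix $e\in\N$ and put $\eta=s^{-e}$. If $s$ is large enough in terms of $e$, then for $1\le n\le L$,
\begin{align*}
\cov_\eta\big(X,(f_s,c),n\big)&\le s^{CL}\eta^{-Dn-(6D+2)s},\\
\cov_\eta\big(\{x:T^{L-1}x\notin H\},(f_s,c,\varphi),L\big)&\le s^{CL}\eta^{-DL-(6D+2)s}.
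\end{align*}
\end{enumerate}
\end{prop}

It is essential that $C$ does not depend on $e$. We prepare the proof with three lemmas.

\begin{lem}\label{lem:order}
For every open cover $U_1,\dots,U_N$ of $X$ there are a colouring $\varphi$ with $\{\varphi_i>0\}\subseteq U_i$ and a continuous function $g$ such that
\[
g(x)\ge|\supp\varphi(x)|-1\quad(x\in X),\qquad \int g\,d\mu<D\quad\text{for all }\mu .
\]
\end{lem}
\begin{proof}
Take a refinement $\mathcal V$ with $\sup_\mu\int\ord(\mathcal V,x)\,d\mu<D$. Assign each member of $\mathcal V$ to one $U_i$ that contains it, and let $V_i$ be the union of the members assigned to $U_i$. Let $\varphi$ be a partition of unity such that the closed support of $\varphi_i$ lies in $V_i$. Choose continuous $\chi_i:X\to[0,1]$ equal to $1$ on this support and to $0$ off $V_i$. Then $g=\sum_i\chi_i-1$ satisfies $g\le\ord(\mathcal V,\cdot)$ and has the required properties.
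\end{proof}

Given $\varphi$ and $g$ as in the lemma, we measure the accumulated excess of parameters by
\[
Q(x)=\max_{n\ge0}\ \sum_{j=0}^{n-1}\big(g(T^{-j}x)-D\big).
\]
By \eqref{eq:ergodic} only boundedly many $n$ matter, so $Q$ is continuous. It obeys Lindley's queueing recursion \cite{Ly}:
\begin{equation}\label{eq:lindley}
Q(Tx)=\max\{0,\ Q(x)+g(Tx)-D\}.
\end{equation}
We record three consequences.
\begin{enumerate}
\item[(Q1)] $Q(Tx)\ge Q(x)-D$, since $g\ge0$.
\item[(Q2)] $\sum_{t=0}^{n-1}g(T^tx)\le Dn+Q(T^{n-1}x)$.
\item[(Q3)] Along the orbits, $Q$ vanishes with uniformly bounded gaps.
\end{enumerate}
For (Q3), note that over an interval $J$ on which $Q>0$, the bounded function $Q$ changes by $\sum_J(g-D)$. By \eqref{eq:ergodic} this bounds $|J|$.

We now replace $\varphi$ by a clock wherever $Q$ is large. Suppose that $\varphi$ is $L$-free, and let $s\le L$. Put $\theta=6Ds+2$ and $Q_j(x)=\max_{|t|\le j}Q(T^tx)$, and write $[y]=\min(1,y_+)$. Fix a smooth function $\psi:\R\to[0,1]$ that is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$. Define
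\begin{gather*}
\rho(x)=[Q_{3s}(x)-\theta+2],\qquad h(x)=\sum_{n\ge0}\ \prod_{j=0}^n\rho(T^{-j}x),\\
\lambda(x)=\frac{\sum_t\psi(t/s)\,[Q_s(T^tx)-\theta+1]}{\sum_t\psi(t/s)} .
\end{gather*}
If $Q(T^{3s}x)=0$, then $Q_{3s}(x)\le6Ds$ by (Q1), and so $\rho(x)=0$. By (Q3) the sum defining $h$ has boundedly many nonzero terms, so $h$ is continuous. It satisfies $h(x)=\rho(x)(h(T^{-1}x)+1)$. A function of this form was used by Lindenstrauss \cite{Ld}. From the definitions,
\begin{align}
Q(x)\ge\theta\ &\Longrightarrow\ \lambda(x)=1,\label{eq:hide}\\
\lambda(x)>0\ &\Longrightarrow\ h(T^tx)=h(x)+t\quad(|t|\le s).\label{eq:clock}
\end{align}
Indeed, $\lambda(x)>0$ gives $Q_{2s}(x)>\theta-1$, and hence $\rho(T^tx)=1$ for $|t|\le s$.

For $y\in\R$ define a probability vector $\omega(y)$, indexed by $i\in\Z/4L$, by
\[
\omega_i(y)=\sum_{j\equiv i}(1-|2y-j|)_+ .
\]
The map $\omega$ is $2L$-periodic and $4$-Lipschitz, and $\omega(y)$ has at most two nonzero entries. For integers $1\le t\le L$ the vectors $\omega(y)$ and $\omega(y+t)$ have disjoint supports. Finally put
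\begin{equation}\label{eq:c}
c(x)=(1-\lambda(x))\,\varphi(x)\ \oplus\ \lambda(x)\,\omega(h(x)).
\end{equation}
This colouring has $4L$ more colours than $\varphi$.

\begin{lem}\label{lem:clock}
The colouring $c$ is $s$-free, and $|\supp c(x)|\le\theta+D+3$ for all $x$. If $Q(T^tx)\ge\theta$ for all $t\in[0,L)$, then the vectors $c(T^tx)$, $t\in[0,L)$, have pairwise disjoint supports.
\end{lem}
\begin{proof}
The first and last assertions follow from \eqref{eq:hide} and \eqref{eq:clock}. If $\lambda(x)<1$, then $g(x)\le Q(x)+D<\theta+D$. This gives the bound on the support.
\end{proof}

The next argument uses Linial's colour reduction \cite{Ln}. Related reductions of covers appear in \cite{Na}.

\begin{lem}\label{lem:few}
There is a constant $C_1$ such that, for every $L$, the space $X$ is covered by at most $C_1L^4$ open sets $U$ satisfying $U\cap T^tU=\emptyset$ for $1\le t\le L$.
\end{lem}
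\begin{proof}
Let $N$ be the least size of such a cover. It is finite because $T$ is aperiodic. Apply Lemma \ref{lem:order}, and then Lemma \ref{lem:clock} with $s=L$. We get an $L$-free colouring $c$ with $N+4L$ colours and with $|\supp c(x)|\le m:=6DL+D+5$.

Put $y=\max(4Lm,(N+4L)^{1/3})$ and choose a prime $q\in(y,2y]$. Assign to the colours $i$ distinct polynomials over $\mathbb F_q$ of degree at most two, with graphs $\Gamma_i\subseteq\mathbb F_q^2$. For $z\in\mathbb F_q^2$ put
\[
c_z=\sum_{i:\,z\in\Gamma_i}c_i,\qquad U_z=\{x: c_z(x)>c_z(T^tx)\text{ for }0<|t|\le L\}.
\]
Each $U_z$ is open and disjoint from $T^tU_z$ for $1\le t\le L$.

Given $x$, pick $i\in\supp c(x)$. At most $2Lm$ colours occur at the points $T^tx$ with $0<|t|\le L$. None of them equals $i$, so their graphs cover at most $4Lm<q$ points of $\Gamma_i$. If $z$ is one of the remaining points of $\Gamma_i$, then $x\in U_z$. By minimality,
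\[
N\le q^2\le\max\big(64L^2m^2,\ 4(N+4L)^{2/3}\big),
\]
which implies $N\le C_1L^4$ with $C_1$ depending only on $D$.
\end{proof}

\begin{proof} (of Proposition \ref{prop:colour})
Apply Lemma \ref{lem:order} to a cover by sets on which $f$ oscillates by less than $\e$, obtaining $\varphi^0$ and $g^0$. These do not depend on $s$. By \eqref{eq:ergodic} there is $C_0$ such that
\begin{equation}\label{eq:base}
\sum_{t\in J}g^0(T^tx)\le D|J|+C_0
\end{equation}
for all $x$ and all intervals $J$. We may assume that each $U_i^0=\{\varphi^0_i>0\}$ is nonempty. Pick $y_i\in f(U_i^0)$.

Intersect the sets $U_i^0$ with the sets from Lemma \ref{lem:few}, and apply Lemma \ref{lem:order} to the resulting cover. This gives an $L$-free colouring $\varphi$ with $O(L^4)$ colours, together with $g$ and $Q$. Let $\bar\varphi_i$ be the sum of the coordinates of $\varphi$ that come from $U_i^0$, and put $f_s=\sum_i\bar\varphi_iy_i$. Then $\|f_s-f\|<\e$ and $|\supp\bar\varphi(x)|-1\le g^0(x)$. Define $c$ by \eqref{eq:c}, and let $H=\{Q\ge\theta\}$. Properties (i) and (ii) follow from Lemma \ref{lem:clock}.

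For the first bound in (iii), put $J=[0,n)$. We partition $X$ according to three kinds of data.

\emph{The weights.} The function $t\mapsto\lambda(T^tx)$ is the restriction to $\Z$ of a smooth function on $\R$ whose $j$th derivative is $O_j(s^{-j})$, uniformly in $x$. Take $j=2e+4$. Record its derivatives of order less than $j$, to precision $\eta s^{-j}$, at points spaced $\sqrt s$ apart. By Taylor's theorem this determines $\lambda(T^tx)$, $t\in J$, to within $\eta/s$. We have recorded $O_e(\sqrt s)$ numbers to polynomial precision. For large $s$ there are at most $s^s$ possibilities.

\emph{The clock.} Cut $[0,L)$ into $K^2$ blocks of length $s$. Record $h$ modulo $2L$ at the first time of each block, to precision $\eta/s$. Again there are at most $s^s$ possibilities. By \eqref{eq:clock}, this and the weights determine $\lambda(T^tx)\omega(h(T^tx))$, $t\in J$, to within $O(\eta/s)$.

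\emph{The colours.} Write $Q(t)$ and $g(t)$ for the values at $T^tx$. By (Q1), the downward steps of $Q$ within $J$ have total length at most $DL$. So some level $\theta'\in[\theta,\theta+s]$ is crossed downwards at most $DK^2$ times. Let $S=\{t\in J:Q(t)<\theta'\}$. Then $J\setminus S$ is a union of at most $DK^2+1$ intervals, and $\lambda=1$ there.

Put $\tilde Q=\min(Q,\theta')$. For $t\in S$, equation \eqref{eq:lindley} gives $g(t)-D\le\tilde Q(t)-\tilde Q(t-1)$. For $t\in J\setminus S$ this increment of $\tilde Q$ is nonnegative. Summing over $J$ yields $\sum_{t\in S}g(t)\le D|S|+\theta'$. Together with \eqref{eq:base}, we obtain for large $s$
\[
\sum_{t\in S}g(T^tx)+\sum_{t\in J\setminus S}g^0(T^tx)\le M:=Dn+(6D+2)s .
\]
Record the set $S$, the supports of $\varphi(T^tx)$ for $t\in S$, and the supports of $\bar\varphi(T^tx)$ for $t\in J\setminus S$. These supports have total size at most $n+M=O(L)$, so there are $s^{O(L)}$ possibilities. In each of these probability vectors, record all but one of the nonzero entries to precision $\eta/s^2$. This gives at most $(2s^2/\eta)^M$ possibilities. The implied constants in this paragraph do not depend on $e$.

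For large $s$, the three kinds of data determine $f_s(T^tx)$ and $c(T^tx)$, $t\in J$, to within $\eta$. This proves the first bound.

If $T^{L-1}x\notin H$, then $\sum_{t\in[0,L)}g(T^tx)\le DL+\theta$ by (Q2). In this case we repeat the argument with $S=J=[0,L)$. The data then determine $\varphi$ as well, which proves the second bound.
\end{proof}

\section{Random band operators}

Fix a smooth function $p:\R\to[0,1]$ with $p=0$ on $(-\infty,\frac25]$ and $p=1$ on $[\frac35,\infty)$. For a self-adjoint matrix $y$, let $N(y>\alpha)$ and $N(y\ge\alpha)$ count the eigenvalues in the indicated range, with multiplicity. Both estimates in Theorem \ref{thm:main} will follow from the next result.

\begin{prop}\label{prop:random}
Let $r>\frac12\dim(X,T)$. Let $a,b\in M_k(A)$ be positive contractions such that
\begin{equation}\label{eq:gap}
N\big(a_x^J>\tfrac15\big)+r|J|\le N\big(b_x^J\ge\tfrac45\big)
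\end{equation}
for all $x$ and all sufficiently long intervals $J$. Let $v_0\in M_k(A)$ and $0<\e<\frac15$. Then there are self-adjoint $\tilde a,\tilde b\in M_k(A)$ and an element $v\in M_k(A)$, within $\e$ of $a$, $b$ and $v_0$ respectively, and $\gamma>0$ such that
\[
\|\pi_x(p(\tilde b)v)\xi\|\ge\gamma\|\xi\|\qquad\text{whenever }x\in X\text{ and }\pi_x(p(\tilde a))\xi=\xi .
\]
If $a,b\in M_k(\C)$, then one can take $\tilde a=a$ and $\tilde b=b$.
\end{prop}

We first set up the construction. Choose $D$ with $\dim(X,T)<D<2r$, and then an integer $K\ge3$ with
\[
\kappa:=2r-D-\frac{6D+2+10k}{K}>0 .
\]
We work with three lengths
\[
s,\qquad w=Ks,\qquad L=K^2s,
\]
and let $s\to\infty$. Constants denoted by $C$ depend neither on $s$ nor on the exponents $e,e'$ below. Constants $C_e$ may depend on $e$, but not on $s$ or $e'$.

Approximate $a,b,v_0$ within $\e/3$ by elements of propagation at most $R$, where $R\ge1$. Leave $a$ and $b$ unchanged if they are scalar matrices. Let $f$ be the list of all the coefficients of these three elements. Apply Proposition \ref{prop:colour} to $f$ with a sufficiently small tolerance. Replace $f$ by $f_s$, and take real parts of the first two elements. This produces $\tilde a,\tilde b,\tilde v_0$ of propagation at most $R$, within $2\e/3$ of $a,b,v_0$. Constant coefficients are not changed by this step. The matrices $\tilde a_x^J$, $\tilde b_x^J$ and $1_J\pi_x(\tilde v_0)$ are $C$-Lipschitz functions of $(f_s(T^tx))_{t\in J}$, with respect to the supremum over $t$.

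For $\chi\in\{c,\varphi\}$ define a random element $V_\chi\in M_k(A)$ by
\[
\pi_x(V_\chi)_{t,t+j}=\sum_i\chi_i(T^tx)\,G^\chi_{i,j}\qquad(0\le j<w),
\]
with all other entries zero. Here the $G^\chi_{i,j}$ are $k\times k$ matrices, all of whose entries are independent standard complex Gaussians.

Let $\mathcal G$ be the event that every $G^\chi_{i,j}$ has norm at most $s$. There are polynomially many of these matrices, so $\mathbb P(\mathcal G)\to1$. On $\mathcal G$ we have $\|V_\chi\|\le s^3$ for large $s$, and $1_J\pi_x(V_\chi)$ is an $s^3$-Lipschitz function of $(\chi(T^tx))_{t\in J}$. Put
\[
v_1=\tilde v_0+s^{-4}V_c .
\]

Let $J=[0,n)$ and $J^\circ=[s,n-s)$. Let $x\in X$, and let $\zeta\in\ell^2([0,n+w))$ satisfy $\|\zeta\|\le1$. We call $(x,\zeta)$ an \emph{$\eta$-solution of length $n$ for $z\in M_k(A)$} if
\[
\big\|p(\tilde a_x^J)1_J\zeta-\zeta\big\|_{J^\circ}\le\eta
\qquad\text{and}\qquad
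\big\|p(\tilde b_x^J)1_J\pi_x(z)\zeta\big\|_{J^\circ}\le\eta .
\]
For an integer $e\ge4$ we single out three types of solution \emph{with parameter $e$}.
\begin{enumerate}
\item[(I)] Here $n=w$ and $z=v_1$. The vector $\zeta$ vanishes on $[w,2w)$, and $\|\zeta\|_{[w-s,w)}\ge s^{-e}$.
\item[(II)] Here $n=L$ and $z=v_1$. For all $t\in J$ we have $T^tx\in H$ and $\|\zeta\|_{[t,t+w)}\ge s^{-e}$.
\item[(III)] Here $n=L$ and $z=v_1+s^{-e}V_\varphi$. We have $T^{L-1}x\notin H$, and $\|\zeta\|_{[t,t+w)}\ge s^{-e}$ for all $t\in J$.
\end{enumerate}

\begin{lem}\label{lem:smallball}
Fix $x$ and $\zeta$, with $\|\zeta\|\le1$, that satisfy the conditions listed in one of the three types. Then for every subspace $E\subseteq\ell^2(J^\circ)$ and every $\beta>0$,
\[
\mathbb P\big(\|P_E\,\pi_x(z)\zeta\|\le\beta\big)\le\big(s^{C_e}\beta^2\big)^{\dim E},
\]
where $P_E$ is the orthogonal projection onto $E$.
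\end{lem}
\begin{proof}
The vector $P_E\pi_x(z)\zeta$ is a translate of a circular complex Gaussian vector. It suffices to show that its covariance is at least $s^{-C_e}$, since this bounds its density.

Put $\zeta^{(t)}=(\zeta_{t+j})_{0\le j<w}$. For $y\in\ell^2(J^\circ)$, the variance of $\ip{\pi_x(V_\chi)\zeta,y}$ equals
\begin{equation}\label{eq:variance}
\sum_i\Big\|\sum_{t\in J^\circ}\chi_i(T^tx)\,y_t\otimes\overline{\zeta^{(t)}}\Big\|^2 .
\end{equation}
Also $\sum_i\chi_i(T^tx)^2\ge s^{-5}$ for every $t$, because there are at most $s^5$ colours.

In type (II) take $\chi=c$, and in type (III) take $\chi=\varphi$. By Proposition \ref{prop:colour}, each colour occurs at no more than one time $t\in J$. So \eqref{eq:variance} is at least $s^{-2e-5}\|y\|^2$.

In type (I) take $\chi=c$, and fix a colour $i$. It occurs at times $t_1<\dots<t_m$ in $J^\circ$ whose gaps exceed $s$, so $m\le K$. On the coordinates $j\in[w-s-t_l,\,w-t_l)$, the vector $\zeta^{(t_l)}$ has norm at least $s^{-e}$. The later vectors $\zeta^{(t_{l+1})},\dots,\zeta^{(t_m)}$ vanish on these coordinates. Hence the Gram matrix of $\zeta^{(t_1)},\dots,\zeta^{(t_m)}$ has determinant at least $s^{-2eK}$. Its norm is at most $K$, so its least eigenvalue is at least $K^{-K}s^{-2eK}$. Thus \eqref{eq:variance} is at least $K^{-K}s^{-2eK-5}\|y\|^2$.

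Since $V_c$ and $V_\varphi$ are independent, their contributions to the covariance add. The lemma follows.
\end{proof}

We combine this with a net argument, as in the study of the least singular value of a random matrix (cf. \cite{RV}).

\begin{lem}\label{lem:nosolution}
For every integer $e\ge4$ there is an integer $e'>e$ such that, with probability tending to one as $s\to\infty$, there is no $s^{-e'}$-solution of type \textup{(I)}, \textup{(II)} or \textup{(III)} with parameter $e$.
\end{lem}
\begin{proof}
Fix a type and put $\eta=s^{-e'}$. Since $s\le n/K$, Proposition \ref{prop:colour}(iii) partitions the set of points $x$ allowed in this type into at most
\[
s^{CL}\eta^{-(D+(6D+2)/K)n}
\]
pieces. Choose a point $x_0$ in each piece. The smooth function $p$ is operator Lipschitz on $[-2,2]$. So on $\mathcal G$, if $(x,\zeta)$ is an $\eta$-solution and $x$ lies in the piece of $x_0$, then $(x_0,\zeta)$ is a $C\eta$-solution. We may assume $C\ge1$.

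Let $I=J$ in type (I), and $I=[0,L+w)$ in the other two types. Put
\[
Z=\operatorname{ran}p(\tilde a_{x_0}^J)+\ell^2(I\setminus J^\circ),\qquad
E=\{y\in\ell^2(J^\circ):p(\tilde b_{x_0}^J)y=y\}.
\]
We have $|I\setminus J^\circ|\le3n/K$ and $|J\setminus J^\circ|\le2n/K$. Since $\tilde a,\tilde b$ are within $\frac15$ of $a,b$, Weyl's inequality gives
\[
\dim Z\le N\big(a_{x_0}^J>\tfrac15\big)+\frac{3kn}K,\qquad
\dim E\ge N\big(b_{x_0}^J\ge\tfrac45\big)-\frac{2kn}K .
\]
By \eqref{eq:gap}, $\dim E-\dim Z\ge(r-5k/K)n$. If $(x_0,\zeta)$ is a $C\eta$-solution, then
\[
\operatorname{dist}(\zeta,Z)\le C\eta\qquad\text{and}\qquad\|P_E\pi_{x_0}(z)\zeta\|\le C\eta .
\]

Consider the vectors $\zeta$ of norm at most one that are allowed in the given type and lie within $C\eta$ of $Z$. Choose a maximal $4C\eta$-separated subset of them. Its projection to $Z$ is $2\eta$-separated, so it has at most $(3/\eta)^{2\dim Z}$ elements. None of these choices depends on the Gaussian matrices.

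On $\mathcal G$ we have $\|z\|\le C$. So the existence of an $\eta$-solution forces $\|P_E\pi_{x_0}(z)\zeta_0\|=O(\eta)$ for one of the points $x_0$ and one of the chosen vectors $\zeta_0$. Both $\dim Z$ and $\dim E$ are at most $2kL$. By Lemma \ref{lem:smallball}, the probability of this event is at most
\[
s^{C_eL}\,\eta^{\,2(r-5k/K)n-(D+(6D+2)/K)n}=s^{C_eL}\,\eta^{\kappa n}\le s^{(C_e-e'\kappa/K)L}.
\]
This tends to zero once $e'>KC_e/\kappa$.
\end{proof}

\begin{proof} (of Proposition \ref{prop:random})
Let $e\mapsto e'$ be the function from Lemma \ref{lem:nosolution}. Define
\[
e_0=4,\qquad e_{j+1}=(e_j+1)'+1,\qquad e_*=e_{2K^2},\qquad e=e_*'+4 .
\]
Take $s$ large. Fix an outcome in $\mathcal G$ for which the conclusion of Lemma \ref{lem:nosolution} holds with each of the parameters $e_j+1$ ($j<2K^2$), $e_*$ and $e$. Put $v=v_1+s^{-e}V_\varphi$. Then $\|v-v_0\|<\e$ and $\|v-v_1\|\le s^{3-e}$.

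By Jackson's theorem there is a polynomial $p_s$ of degree at most $s/R-1$ with $|p-p_s|\le\gamma$ on $[-2,2]$, where $\gamma=\gamma(s)>0$ decays faster than every power of $s$. We show that this $\gamma$ works when $s$ is large. Suppose instead that there are $x$ and a unit vector $\xi$ with
\[
\pi_x(p(\tilde a))\xi=\xi\qquad\text{and}\qquad\|\pi_x(p(\tilde b)v)\xi\|<\gamma .
\]

\emph{Step 1: localization.} The vectors $\alpha=\pi_x(p_s(\tilde a))\xi-\xi$ and $\beta=\pi_x(p_s(\tilde b)v)\xi$ have norm at most $C\gamma$. With $\Omega=[-L,4L)$ we have
\[
\sum_{t\in\Z}\Big(\|\xi\|^2_{\Omega+t}+\gamma^{-2}\|\alpha\|^2_{\Omega+t}+\gamma^{-2}\|\beta\|^2_{\Omega+t}\Big)\le Cw=C\sum_{t\in\Z}\|\xi\|^2_{[t,t+w)} .
\]
So the same inequality holds between the summands for some $t$ with $\|\xi\|_{[t,t+w)}>0$. Replace $x$ by $T^tx$, translate $\xi$, and rescale. We may then assume that
\[
\|\xi\|_\Omega\le1,\qquad\|\alpha\|_\Omega\le\gamma,\qquad\|\beta\|_\Omega\le\gamma,\qquad\|\xi\|_{[0,w)}\ge s^{-4}.
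\]

The elements $p_s(\tilde a)$ and $p_s(\tilde b)$ have propagation at most $s-R$. Their rows indexed by $J^\circ$ therefore agree with those of $p_s(\tilde a_x^J)$ and $p_s(\tilde b_x^J)$, and involve only the coordinates in $[R,n-R)$. On those coordinates $\pi_x(v)\xi$ depends only on the restriction of $\xi$ to $[0,n+w)$. The same holds for translates of $J$, and we obtain the following fact.
\begin{enumerate}
\item[$(*)$] Let $-w\le t\le2L$ and $n\in\{w,L\}$. Then $\big(T^tx,(\xi_{t+j})_{0\le j<n+w}\big)$ is a $C\gamma$-solution of length $n$ for $v$. It is also a $(C\gamma+s^{3-e})$-solution for $v_1$.
\end{enumerate}

\emph{Step 2: unique continuation.} We claim that for $0\le j\le2K^2$,
\[
\|\xi\|_{[t,t+w)}\ge s^{-e_j}\qquad(0\le t\le js).
\]
This holds for $j=0$. Assume it for some $j<2K^2$. Suppose that $js<t\le(j+1)s$ and $\|\xi\|_{[t,t+w)}<s^{-e_{j+1}}$. Since $[js,js+w)\subseteq[t-s,t+w)$, we get
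\[
\|\xi\|_{[t-s,t)}\ge s^{-e_j}-s^{-e_{j+1}}\ge s^{-e_j-1}.
\]
Take the solution of length $w$ that $(*)$ provides at time $t-w$, and replace the second half of its vector by zero. The result has type (I) with parameter $e_j+1$. Its error is at most
\[
C\gamma+s^{3-e}+Cs^{-e_{j+1}}\le s^{-(e_j+1)'} .
\]
No such solution exists, so the claim follows. In particular, $\|\xi\|_{[t,t+w)}\ge s^{-e_*}$ for all $0\le t\le2L$.

\emph{Step 3: a long segment.} Suppose first that $T^tx\in H$ for all $t\in[L,2L)$. Then $(*)$ at time $L$ gives a solution of type (II) with parameter $e_*$. Its error is at most $C\gamma+s^{3-e}\le s^{-e_*'}$.

Otherwise $T^tx\notin H$ for some $t\in[L,2L)$. Then $(*)$ at time $t-L+1$ gives a solution of type (III) with parameter $e$. Its error is at most $C\gamma\le s^{-e'}$.

Both cases contradict our choice of the Gaussian matrices.
\end{proof}

\section{Comparison and stable rank}

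It remains to pass from traces to the eigenvalue counts in \eqref{eq:gap}. For this we use a standard Szeg\H{o} type estimate.

\begin{lem}\label{lem:szego}
Let $y\in M_k(A)$ be self-adjoint and let $F:\R\to\R$ be continuous. Then, uniformly in $x$ and in the interval $J$,
\[
\Tr F(y_x^J)=\sum_{t\in J}\Tr\pi_{T^tx}(F(y))_{0,0}+o(|J|)\qquad(|J|\to\infty).
\]
\end{lem}
\begin{proof}
If $F$ is a polynomial and $y$ has finite propagation, then the diagonal entries of $F(y_x^J)$ and $\pi_x(F(y))$ agree except within a bounded distance of the ends of $J$. In general, approximate $F$ uniformly on $[-\|y\|,\|y\|]$ by a polynomial, and then approximate $y$ in norm.
\end{proof}

\begin{proof} (of Theorem \ref{thm:main})
Let $r>\frac12\dim(X,T)$. Let $a,b\in M_k(A)$ be positive, with $d_\tau(a)+r<d_\tau(b)$ for every tracial state $\tau$. Fix $\delta>0$. It suffices to show that $(a-\delta)_+\precsim b$.

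Put $a_1=\min(1,a/\delta)$ and $b_m=\min(1,mb)$. On $[0,1]$ define $F_1(y)=\min(1,5y)$ and $F_2(y)=(5y-4)_+$. Then $\tau_\mu(F_1(a_1))\le d_{\tau_\mu}(a)$, while $\tau_\mu(F_2(b_m))$ increases to $d_{\tau_\mu}(b)$ as $m\to\infty$. The set of invariant measures is compact, so there is $m$ with
\[
\tau_\mu(F_1(a_1))+r<\tau_\mu(F_2(b_m))\qquad\text{for all }\mu .
\]
By \eqref{eq:ergodic} and Lemma \ref{lem:szego}, for all $x$ and all sufficiently long $J$,
\begin{align*}
N\big((a_1)_x^J>\tfrac15\big)+r|J|&\le\Tr F_1\big((a_1)_x^J\big)+r|J|\\
&\le\Tr F_2\big((b_m)_x^J\big)\le N\big((b_m)_x^J\ge\tfrac45\big).
\end{align*}
Apply Proposition \ref{prop:random} to $a_1$ and $b_m$, with $v_0=0$. Put $y=(\tilde a-\frac35)_+$. Then $p(\tilde a)y=y$, so the proposition applies to every vector in the range of $\pi_x(y)$. Since the $\pi_x$ are jointly faithful,
\[
\gamma^2y^2\le yv^*p(\tilde b)^2vy .
\]
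Thus $y\precsim p(\tilde b)$. We also have $a_1-\frac45\le y$ and $\tilde b-\frac25\le b_m$. Altogether,
\[
(a-\delta)_+\precsim\big(a_1-\tfrac45\big)_+\precsim y\precsim p(\tilde b)\precsim\big(\tilde b-\tfrac25\big)_+\precsim b_m\precsim b .
\]
This proves the bound on the radius of comparison.

For the stable rank let $k=\lfloor\frac12\dim(X,T)\rfloor+2$ and $r=k-1$, so that $r>\frac12\dim(X,T)$. Let $a=\operatorname{diag}(1,0,\dots,0)$ and $b=1_k$. These satisfy \eqref{eq:gap}. Given a tuple in $A^k$, let $v_0$ be a matrix having it as its first column. Proposition \ref{prop:random} provides $v$, arbitrarily close to $v_0$, and $\gamma>0$ such that $\sum_iv_{i1}^*v_{i1}\ge\gamma^2$. Hence $\tsr(A)\le k$.
\end{proof}

\begin{proof} (of Corollary \ref{cor:main} and Theorem \ref{thm:sharp})
A subshift of $([0,1]^d)^\Z$ has dynamical dimension at most $d$, so the corollary follows from Theorem \ref{thm:main}. For Theorem \ref{thm:sharp}, take the system of Section 3 with $(d+4)\e\le\delta$. It is aperiodic and has mean dimension zero by Lemma \ref{lem:example}. The lower bound is Proposition \ref{prop:lower}, and the upper bound is the corollary.
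\end{proof}

\end{document}
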